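\documentclass[a4paper,leqno,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bra}{\langle}
\newcommand{\ket}{\rangle}
\newcommand{\pf}{\par\noindent\textbf{Proof.~}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proper}[thm]{Property}
\newtheorem{lem}[thm]{Lemma}

\title{The index gap above the catenoid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove that a complete, connected, embedded minimal
hypersurface with finite total curvature in $\R^{n+1}$, $n\ge 3$, is a
hyperplane, is a catenoid, or has Morse index at least $n-1$. In
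particular, index two does not occur when $n\ge 4$. The bound is sharp
up to an additive constant: in every dimension, there is such a
hypersurface with three ends and index at most $n+4$.
\end{abstract}

\textbf{Mathematics Subject Classification (2020):} 53A10, 53C42,
58E12.

\medskip

\textbf{Key words:} Minimal hypersurfaces. Catenoid. Jacobi fields.
Index.

\section{Introduction}\label{S-intro}

In 1989, F.~L\'opez and A.~Ros \cite{LR} proved that the catenoid and
Enneper's surface are the only complete two-sided minimal surfaces of
index one in $\R^3$. Among embedded surfaces, the catenoid is followed
by a gap: O.~Chodosh and D.~Maximo \cite{CM1,CM2} showed that the index
is never equal to two or three. These results rely on complex analysis
and on classification theorems which are specific to surfaces.

\bigskip

Much less is known about complete, connected, embedded minimal
hypersurfaces with finite total curvature in $\R^{n+1}$, $n\ge3$. The
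stable ones are hyperplanes \cite{SZ}, and the catenoid has index one
\cite{TZ}. O.~Chodosh and M.~Gianocca \cite{CG} recently proved that no
other hypersurface in this class has index one. This leaves the
question of the next value of the index and, to begin with, of the
existence of hypersurfaces of index two.

\bigskip

In this paper, we determine the next value up to a bounded error. Let
$i(n)$ be the least index of a hypersurface in the above class which is
neither a hyperplane nor a catenoid. We prove that
\[
n-1\ \le\ i(n)\ \le\ n+4 ,
\]
see Theorems \ref{T-gap} and \ref{T-ex}. The values $2,\dots,n-2$ are
therefore omitted. In low dimensions the curvature assumption can be
dropped: a complete, connected, two-sided, embedded minimal
hypersurface cannot have index two in $\R^5$, nor index two or three in
$\R^6$. For $n=3$, our lower bound only recovers the theorem of Chodosh
and Gianocca, and we do not decide whether index two occurs in $\R^4$.

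\bigskip

The argument of \cite{CG} belongs to a line of work in which test
functions are built from harmonic $1$-forms. This method bounds the
index from below in terms of the number of ends and of the first Betti
number, see C.~Li \cite{CLi}, and \cite{CG,JLi} for refinements. As far
as we know, none of these estimates excludes index two.

\bigskip

We use no harmonic forms, and show instead that a small index forces
rotational symmetry. Foliate the space by the round $2$-spheres centered
on an axis of codimension three, perpendicular to the ends. The
conformal vector fields of these spheres provide three test functions.
The sum of their second variations is negative, unless the hypersurface
is invariant under the rotations about the axis. When the index is
small, a topological argument yields an axis for which the sum cannot be
negative. Finally, when there are at least three ends, each group of
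rotations obtained in this way contributes three to the index, through
the Jacobi fields associated with translations.

\bigskip

Several of these ideas have a history. Averaging the second variation
over the conformal fields of a sphere is due to Lawson and Simons
\cite{LS}, see also \cite{TU} for products. Choosing a center in order to
achieve orthogonality goes back to Hersch \cite{He}, and Pacella and Weth
\cite{PW} used the Borsuk--Ulam theorem to deduce symmetry from an index
bound for semilinear equations. Our examples are made of three
hyperplanes and three necks. Constructions of this kind are due to
Traizet \cite{Tr} in $\R^3$ and to Coutant \cite{Co} in higher
dimensions, see also \cite{FP}. We include a proof in the case we need,
and we only claim novelty for the resulting bound on $i(n)$.

\bigskip

Section \ref{S-pre} collects notation and known facts. The lower bound
is proved in Section \ref{S-gap}, and the upper bound in Section
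\ref{S-ex}. Appendix A contains the topological lemma.

\section{Preliminaries}\label{S-pre}

Throughout the paper $n\ge3$, and $\Sigma\subset\R^{n+1}$ is a complete,
connected, embedded minimal hypersurface with \emph{finite total
curvature}, $\int_\Sigma|A|^n<\infty$.

By \cite{An,Ty}, $\Sigma$ is proper and has finitely many ends, each of
which is regular at infinity in the sense of \cite{Sc}. Because $\Sigma$
is embedded, the asymptotic hyperplanes are parallel. We can therefore
choose coordinates $(x,z)\in\R^n\times\R$ and a radius $R_0$ such that
$\Sigma\cap\{|x|\le R_0\}$ is compact, and such that the rest of $\Sigma$
consists of the graphs over $\{|x|>R_0\}$ of functions $u_1>\dots>u_k$
with
\begin{equation}\label{E-ends}
D^j(u_i-h_i)=O(|x|^{2-n-j}),\qquad j=0,1,2,
\end{equation}
for some constants $h_1\ge\dots\ge h_k$. We call the vectors of
$\R^n\times\{0\}$ \emph{horizontal}.

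\begin{proper}[Few ends]\label{P-ends}
If $k=1$, then $\Sigma$ is a hyperplane. If $k=2$, then $\Sigma$ is a
catenoid.
\end{proper}

The first statement is the maximum principle for the harmonic function
$z$. The second one is Schoen's theorem \cite{Sc}.

\bigskip

The hypersurface $\Sigma$ separates $\R^{n+1}$ into two components. Let
$\nu$ be a unit normal, let $A=-d\nu$, and write $\nu_a=\bra\nu,a\ket$.
The Jacobi operator and the index form are
\[
J=-\Delta-|A|^2,\qquad
Q(u,v)=\int_\Sigma\bra\nabla u,\nabla v\ket-|A|^2uv,\qquad Q(u)=Q(u,u).
\]
The index $\Ind(\Sigma)$ is the largest dimension of a subspace of
$C_0^\infty(\Sigma)$ on which $Q$ is negative definite. It is finite
\cite{Ty}. We work in the space
\[
\cH=\cH(\Sigma)=\{u\in L^{2n/(n-2)}(\Sigma)~|~\nabla u\in L^2(\Sigma)\}.
\]
By H\"older's inequality, $Q$ is continuous on $\cH$, and the usual
cut-off functions show that $C_0^\infty(\Sigma)$ is dense in $\cH$. We may
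thus replace $C_0^\infty(\Sigma)$ by $\cH$ in the definition of the index.

A \emph{Jacobi field} is a solution of $Ju=0$ on $\Sigma$. Jacobi fields
are real analytic, and $u\in\cH$ is a Jacobi field if and only if
$Q(u,\cdot)$ vanishes on $\cH$. The normal component of a Killing field
is a Jacobi field.

\begin{proper}[Horizontal fields]\label{P-hor}
Let $V$ be a Lipschitz vector field on $\R^{n+1}$ with horizontal values.
Then $u=\bra V,\nu\ket$ belongs to $\cH$, and
\begin{equation}\label{E-dec}
|u|\le C(1+|x|)^{2-n},\qquad|\nabla u|\le C(1+|x|)^{1-n},
\end{equation}
where $C$ only depends on $\Sigma$ and on bounds for $|V(0)|$ and for the
Lipschitz constant of $V$. If $\Sigma$ is not a hyperplane and $a\ne0$ is
horizontal, then $\nu_a\not\equiv0$.
\end{proper}

\pf By (\ref{E-ends}), the horizontal part of $\nu$ is $O(|x|^{1-n})$ and
$|A|=O(|x|^{-n})$. This gives (\ref{E-dec}). If $\nu_a\equiv0$, then
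$\Sigma$ is invariant under the translations along $a$. Since $|A|$ tends
to zero at infinity, it follows that $A\equiv0$. \qed

\begin{proper}[Index criterion]\label{P-ind}
Let $N\subset\cH$ be a subspace on which $Q\le0$, and which contains no
non-zero Jacobi field. Then $\dim N\le\Ind(\Sigma)$.
\end{proper}

\pf Let $N_-$ be a negative definite subspace of dimension
$\Ind(\Sigma)$, and let $N_-^\perp$ be its $Q$-orthogonal complement. Then
$\cH=N_-\oplus N_-^\perp$ and $Q\ge0$ on $N_-^\perp$. If
$u\in N\cap N_-^\perp$, then $Q(u)=0$. By the Cauchy--Schwarz inequality,
$Q(u,\cdot)$ vanishes on $N_-^\perp$, hence on $\cH$, so that $u=0$. \qed

\section{Embedded minimal hypersurfaces in $\R^{n+1}$}\label{S-gap}

\subsection{Basic formulas}

Let $E\subset\R^n$ be a $3$-dimensional linear subspace, let $P_E$ be the
orthogonal projection of $\R^{n+1}$ onto $E$, and let $p\in E$. We set
\[
y=P_Ex-p,\qquad\rho=|y|,\qquad\theta=y/\rho,\qquad
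\Pi=P_E-\theta\otimes\theta .
\]
The \emph{axis} $\{\rho=0\}$ is an affine subspace of dimension $n-2$, so
that it meets $\Sigma$ in a set of measure zero. Let
$\SO(E,p)\simeq\SO(3)$ be the group of rotations about the axis. Away
from the axis, its orbits are round $2$-spheres, and $\Pi$ is the
orthogonal projection onto their tangent planes. Hence, $\Sigma$ is
invariant under $\SO(E,p)$ if and only if $\Pi\nu=0$ on
$\Sigma\cap\{\rho>0\}$.

For $a\in E$, we introduce the vector field and the function
\[
V_a=\rho\,\Pi a=\rho\,a-\bra a,\theta\ket\,y,\qquad
Y_a=\bra V_a,\nu\ket,
\]
extended by zero on the axis. Both depend linearly on $a$. From
$D\rho(v)=\bra\theta,v\ket$ and $D\theta(v)=\Pi v/\rho$, we obtain
\begin{equation}\label{E-DV}
DV_a(v)=\bra\theta,v\ket\,a-\bra a,v\ket\,\theta-\bra a,\theta\ket\,\Pi v .
\end{equation}
In particular, $V_a$ is Lipschitz with constant at most $3|a|$, and
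$Y_a\in\cH$.

\begin{lem}\label{L-trace}
For any orthonormal basis $e_1,e_2,e_3$ of $E$,
\begin{equation}\label{E-trace}
\sum_{j=1}^3Q(Y_{e_j})=-\int_\Sigma|\Pi\nu|^4 .
\end{equation}
\end{lem}

\pf We first work away from the axis. Let $(\varepsilon_i)$ be a local
orthonormal frame of $\Sigma$. Since $\Delta\nu=-|A|^2\nu$, we have
\[
JY_a=-\bra\Delta V_a,\nu\ket
+2\sum_i\bra DV_a(\varepsilon_i),A\varepsilon_i\ket .
\]
The first two terms of (\ref{E-DV}) define a skew-symmetric map, and do
not contribute to the last sum. Hence,
\begin{equation}\label{E-JY}
JY_a=-\bra\Delta V_a,\nu\ket\quad\text{at the points where }
\bra a,\theta\ket=0 .
\end{equation}
At such a point, differentiating (\ref{E-DV}) gives
\[
\rho\,D^2V_a(v,v)=|\Pi v|^2a-2\bra a,v\ket\,\Pi v .
\]
Because $\Pi$ has rank two, the trace of this expression over $\R^{n+1}$
is $2a-2a=0$. Since $\Sigma$ is minimal, $\Delta V_a$ is the trace of
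$D^2V_a$ over the tangent space, so that
\begin{equation}\label{E-LV}
\rho\,\Delta V_a=-\rho\,D^2V_a(\nu,\nu)
=2\bra a,\nu\ket\,\Pi\nu-|\Pi\nu|^2a .
\end{equation}
Fix $q\in\Sigma$ with $\rho(q)>0$, and take for $a$ the constant vector
$\sum_jY_{e_j}(q)\,e_j=(\rho\,\Pi\nu)(q)$. It is orthogonal to
$\theta(q)$. By linearity in $a$, Equations (\ref{E-JY}) and (\ref{E-LV})
give, at the point $q$,
\begin{equation}\label{E-point}
\sum_jY_{e_j}\,JY_{e_j}=JY_a=-|\Pi\nu|^4 .
\end{equation}

Let $\eta:\R\to[0,1]$ be smooth, equal to $0$ on $]-\infty,1]$ and to $1$
on $[2,\infty[$. Multiply (\ref{E-point}) by
$\eta(\rho/\epsilon)\big(1-\eta(|x|/R)\big)$ and integrate by parts. We
have $|Y_{e_j}|\le\rho$, and $\nabla Y_{e_j}$ is bounded. The term which
contains the derivative of the first factor is therefore bounded by a
constant times the volume of
$\Sigma\cap\{\rho\le2\epsilon,\ |x|\le2R\}$, and it tends to zero with
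$\epsilon$. By (\ref{E-dec}), the term which contains the derivative of
the second factor is $O(R^{2-n})$. Letting $\epsilon\to0$ and then
$R\to\infty$, we obtain (\ref{E-trace}). \qed

\subsection{Axes at infinity}

Given a subspace $F\subset\R^n$ of dimension at least three, let $\cK(F)$
be the compact space of pairs $(e,t)$, where $e=(e_1,e_2,e_3)$ is an
orthonormal triple in $F$ and $t\in[0,\infty]$. We write
$x_j=\bra x,e_j\ket$ and $\nu_j=\bra\nu,e_j\ket$.

When $t<\infty$, we take $E=\mathrm{span}(e_1,e_2,e_3)$ and $p=-te_3$, and
we define $U_j=\bra V_{e_j}-V_{e_j}(0),\nu\ket$. Explicitly,
\begin{equation}\label{E-U}
U_1=Y_{e_1}-t\nu_1,\qquad U_2=Y_{e_2}-t\nu_2,\qquad U_3=Y_{e_3}.
\end{equation}
When $t=\infty$, we let $\Pi$ be the orthogonal projection onto
$\mathrm{span}(e_1,e_2)$, and we define
\begin{equation}\label{E-Uinf}
U_1=x_3\nu_1-x_1\nu_3,\quad U_2=x_3\nu_2-x_2\nu_3,\quad
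U_3=-(x_1\nu_1+x_2\nu_2).
\end{equation}
In this case, $U_1$ and $U_2$ are the Jacobi fields associated with two
rotations.

\begin{lem}\label{L-cont}
The maps $U_j:\cK(F)\to\cH$ are continuous, and
\begin{equation}\label{E-traceU}
\sum_{j=1}^3Q(U_j)=-\int_\Sigma|\Pi\nu|^4\qquad\text{on }\cK(F).
\end{equation}
If $\Sigma$ is not a hyperplane, this quantity is negative when
$t=\infty$. In particular, $Q(x_1\nu_1+x_2\nu_2)<0$.
\end{lem}

\pf The fields $V_{e_j}-V_{e_j}(0)$ vanish at the origin and have
Lipschitz constant at most $3$. The functions $U_j$ therefore satisfy
(\ref{E-dec}) with a constant which does not depend on $(e,t)$.

When the parameters converge to a limit with $t<\infty$, these fields and
their derivatives converge at every point outside the limit axis. When
$t\to\infty$, the vector $\theta$ tends to $e_3$ locally uniformly. By
(\ref{E-DV}), the three fields then converge in
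$C^1_{\mathrm{loc}}(\R^{n+1})$ to
\[
x_3e_1-x_1e_3,\qquad x_3e_2-x_2e_3,\qquad-(x_1e_1+x_2e_2).
\]
Continuity follows by dominated convergence.

For $t<\infty$, Equation (\ref{E-traceU}) is Lemma \ref{L-trace}, because
$\nu_1$ and $\nu_2$ are Jacobi fields in $\cH$. It extends to $t=\infty$ by
dominated convergence. There, $|\Pi\nu|^2=\nu_1^2+\nu_2^2$, and Property
\ref{P-hor} gives the last statements. \qed

\subsection{Jacobi fields on invariant hypersurfaces}\label{SS-jf}

In this subsection, we assume that $\Sigma$ is invariant under
$\SO(E,p)$. The normal $\nu$ is then equivariant and, for $a\in E$,
\begin{equation}\label{E-nua}
\nu_a=\bra\nu,\theta\ket\,\bra a,\theta\ket\ \text{ where }\rho>0,
\qquad\nu_a=0\ \text{ where }\rho=0 .
\end{equation}

\begin{lem}\label{L-sign}
If $\Sigma$ has at least three ends, the function $\bra\nu,\theta\ket$
takes both signs on $\Sigma\cap\{\rho>0\}$.
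\end{lem}

\pf Otherwise, we may choose $\nu$ so that $\bra\nu,\theta\ket\ge0$. For
$a\in E\setminus\{0\}$, the Jacobi field $\nu_a$ is non-negative on the
open set $\Sigma\cap\{\bra a,y\ket>0\}$. It is analytic and not
identically zero, hence positive on this set by the strong maximum
principle. It follows that $\bra\nu,\theta\ket>0$ on
$\Sigma\cap\{\rho>0\}$.

Let $W$ be the component of $\R^{n+1}\setminus\Sigma$ out of which $\nu$
points. Call \emph{ray} a half-line $\{q+s\theta~|~s>0\}$, where $q$ is on
the axis and $\theta\in E$ is a unit vector. Whenever a ray meets
$\Sigma$, it does so transversally and leaves $W$. Looking at the last
intersection point, we see that a ray which lies in $W$ for large $s$
does not meet $\Sigma$.

Over $\{|x|>R_0\}$, the regions $\{u_2<z<u_1\}$ and $\{u_3<z<u_2\}$ lie on
opposite sides of $\Sigma$. One of them, say $\{u_{i+1}<z<u_i\}$, is
contained in $W$. Then $\nu$ is a positive multiple of $(-Du_i,1)$ on the
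graph of $u_i$, and of $(Du_{i+1},-1)$ on the graph of $u_{i+1}$.
Consequently, along the horizontal projection of any ray and for large
$s$, the function $u_i$ strictly decreases to $h_i$, while $u_{i+1}$
strictly increases to $h_{i+1}\le h_i$. For large $s$, we thus have
\[
u_{i+1}<h_i<u_i .
\]
This shows that $z-h_i$ takes both signs on $\Sigma$, and that no ray at
height $h_i$ meets $\Sigma$. The zero set of $z-h_i$ on $\Sigma$ is
therefore contained in the $(n-3)$-dimensional affine space
$\{\rho=0,\ z=h_i\}$. A closed set of Hausdorff dimension at most $n-3$
cannot disconnect $\Sigma$, and we have reached a contradiction. \qed

Let $\Sigma_+=\Sigma\cap\{\rho>0,\ \bra\nu,\theta\ket>0\}$. For $a\in E$,
we define the \emph{truncated Jacobi field}
\[
T_a=\nu_a\ \text{ on }\Sigma_+,\qquad
T_a=0\ \text{ on }\Sigma\setminus\Sigma_+ .
\]

\begin{lem}\label{L-trunc}
Assume that $\Sigma$ has at least three ends.
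\begin{enumerate}
\item The function $T_a$ belongs to $\cH$, and $Q(T_a)=0$.
\item If $a\ne0$, then $T_a$ is not a Jacobi field.
\item There exists $g\in\SO(E,p)$ such that $T_a\circ g=-T_a$.
\end{enumerate}
\end{lem}

\pf By (\ref{E-nua}), $\nu_a$ vanishes on the boundary of $\Sigma_+$. Hence
$T_a$ is locally Lipschitz, belongs to $\cH$, and satisfies
$Q(T_a)=Q(T_a,\nu_a)=0$. By Lemma \ref{L-sign}, the invariant set
$\Sigma_+$ is not empty, and its complement has interior points. For
$a\ne0$, the function $T_a$ thus vanishes on an open set without being
identically zero, so that it is not analytic. For Assertion 3, take a
rotation whose linear part maps $a$ to $-a$. \qed

\subsection{The index of $\Sigma$}

We are now ready to prove the lower bound.

\begin{thm}\label{T-gap}
Let $\Sigma\subset\R^{n+1}$, $n\ge3$, be a complete, connected, two-sided,
embedded minimal hypersurface which is neither a hyperplane nor a
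catenoid.
\begin{enumerate}
\item If $\Sigma$ has finite total curvature, then $\Ind(\Sigma)\ge n-1$.
\item If $n\le5$, the same inequality holds with no assumption on the
curvature.
\end{enumerate}
\end{thm}

\pf \emph{Assertion 1.} By Property \ref{P-ends}, $\Sigma$ has at least
three ends. Call a $3$-dimensional subspace $E\subset\R^n$
\emph{rotational} if $\Sigma$ is invariant under $\SO(E,p)$ for some
$p\in E$. Choose a maximal family $E_1,\dots,E_m$ of mutually orthogonal
rotational subspaces, possibly empty, with corresponding points $p_i$.
Let
\[
G=\prod_{i=1}^m\SO(E_i,p_i),\qquad
F=\R^n\cap(E_1\oplus\dots\oplus E_m)^\perp,\qquad\ell=\dim F=n-3m .
\]
The space $F$ contains no rotational subspace. Among the spaces of
$G$-invariant functions in $\cH$ on which $Q$ is negative definite, choose
one of largest dimension, $N_0$. We claim that
\begin{equation}\label{E-claim}
\dim N_0\ge\ell-1 .
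\end{equation}

$\rhd$ If $\ell\le1$, there is nothing to prove.

\medskip

$\rhd$ If $\ell=2$, take an orthonormal basis $e_1,e_2$ of $F$. The
function $x_1\nu_1+x_2\nu_2$ is $G$-invariant, and $Q$ is negative on it by
Lemma \ref{L-cont}, applied to $\cK(\R^n)$.

\medskip

$\rhd$ If $\ell\ge3$, assume that $N_0$ is spanned by $\ell-2$ functions
$\varphi_1,\dots,\varphi_{\ell-2}$, some of which may be zero. Form the
orthogonal sum $F\oplus\R e_0$, where $e_0$ is an auxiliary unit vector.
For $(e,t)\in\cK(F)$, set
\[
\hat e_3=\frac{e_3+te_0}{\sqrt{1+t^2}}\ \text{ if }t<\infty,\qquad
\hat e_3=e_0\ \text{ if }t=\infty,\qquad
P(e,t)=\mathrm{span}(e_1,e_2,\hat e_3).
\]
Every $3$-dimensional subspace of $F\oplus\R e_0$ meets $F$ in dimension at
least two. It follows that $P$ is a continuous map from $\cK(F)$ onto the
Grassmannian $\Gr_3(F\oplus\R e_0)$. By compactness, it is a quotient map.
For $\varphi\in\cH$, consider the vector
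\[
\sigma_\varphi(e,t)=Q(U_1,\varphi)\,e_1+Q(U_2,\varphi)\,e_2
+Q(U_3,\varphi)\,\hat e_3\ \in\ P(e,t).
\]
It is continuous in $(e,t)$ by Lemma \ref{L-cont}. Let us check that it
only depends on the subspace $P=P(e,t)$. This subspace determines $t$,
through the length of the projection of $e_0$ onto $P$.
\begin{itemize}
\item If $t=0$, then $E=P$ and $p=0$, and $\sigma_\varphi$ is the vector of
$E$ dual to the linear form $a\mapsto Q(Y_a,\varphi)$.
\item If $0<t<\infty$, then $P$ determines $e_3$ and the plane
$P\cap F=\mathrm{span}(e_1,e_2)$, hence $E$ and $p$. By (\ref{E-U}), we
have $Q(U_j,\varphi)=Q(Y_{e_j},\varphi)$. Since $Y_a$ is linear in $a$,
the vector $\sigma_\varphi$ does not depend on the orthonormal basis
$e_1,e_2$ of $P\cap F$.
\item If $t=\infty$, then (\ref{E-Uinf}) gives
$\sigma_\varphi=-Q(x_1\nu_1+x_2\nu_2,\varphi)\,e_0$, which only depends on
$P\cap F=\mathrm{span}(e_1,e_2)$.
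\end{itemize}
Each $\sigma_\varphi$ is thus a continuous section of the tautological
bundle over $\Gr_3(\R^{\ell+1})$. By Lemma \ref{L-top} in Appendix A, the
sections $\sigma_{\varphi_1},\dots,\sigma_{\varphi_{\ell-2}}$ have a common
zero $P(e,t)$. The corresponding functions $U_1,U_2,U_3$ are
$Q$-orthogonal to $N_0$. They only involve the components of $x$ and $\nu$
in $F$, so that they are $G$-invariant. By the choice of $N_0$, we must
have $Q(U_j)\ge0$ for each $j$. Lemma \ref{L-cont} now shows that
$t<\infty$ and that $\Pi\nu\equiv0$. The subspace
$\mathrm{span}(e_1,e_2,e_3)$ of $F$ is therefore rotational. This
contradiction proves (\ref{E-claim}).

\medskip

Let $T^i_a$, $a\in E_i$, be the truncated Jacobi fields associated with
$\SO(E_i,p_i)$. They are invariant under the other factors of $G$.
Consider a function
\[
u=u_0+T^1_{a_1}+\dots+T^m_{a_m},\qquad u_0\in N_0,\quad a_i\in E_i .
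\]
By Lemma \ref{L-trunc}, there exists $g_i\in\SO(E_i,p_i)$ which changes the
sign of $T^i_{a_i}$, and which fixes all the other terms. Since $g_i$
preserves $Q$, the terms are mutually $Q$-orthogonal, and
$Q(u)=Q(u_0)\le0$.

Assume that $u$ is a Jacobi field, possibly zero. Then so is
$u-u\circ g_i=2T^i_{a_i}$, and Lemma \ref{L-trunc} gives $a_i=0$ for all
$i$. It follows that $Q(u_0)=0$, and hence that $u_0=0$. The functions $u$
therefore form a space of dimension $\dim N_0+3m$ to which Property
\ref{P-ind} applies. We conclude that
\[
\Ind(\Sigma)\ge(\ell-1)+3m=n-1 .
\]

\emph{Assertion 2.} We may assume that the index is finite. For
$n=3,4,5$, a complete two-sided minimal hypersurface of finite index in
$\R^{n+1}$ has finite total curvature, by \cite{CL}, \cite{CLMS} and
\cite{Ma} respectively (see also the introduction of \cite{CG}). We can
then apply Assertion 1. \qed

\textbf{Remarks.}
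\begin{enumerate}
\item The proof does not use the classification of hypersurfaces of index
one. It gives another proof of the main theorem of \cite{CG}.
\item If $E$ has dimension $\mu$, the computation of Lemma \ref{L-trace}
gives the integrand $-|\Pi\nu|^2(\mu-3+|\Pi\nu|^2)$. It has the wrong sign
when $\mu=2$. This is why the method stops at $n-1$.
\end{enumerate}

\section{Hypersurfaces with three ends in $\R^{n+1}$}\label{S-ex}

In this section, $e_1,\dots,e_n,e_z$ is the canonical basis of $\R^{n+1}$.

\subsection{Jacobi fields on the catenoid}

The catenoid with neck radius one is
\[
\cC=\{|x|\ge1,\ |z|=h-\gamma(|x|)\},\qquad
\gamma(r)=\int_r^\infty\frac{d\tau}{\sqrt{\tau^{2n-2}-1}},\quad
h=\gamma(1).
\]
At infinity, $\gamma(|x|)$ is equivalent to $\Phi(x)=|x|^{2-n}/(n-2)$. The
following facts are well known, see \cite{FP,TZ,BS}.

\begin{lem}\label{L-cat}
The catenoid has the following properties.
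\begin{enumerate}
\item A Jacobi field on $\cC$ which tends to zero at infinity is of the
form $\nu_a$, with $a$ horizontal.
\item There exist $\zeta_0,\dots,\zeta_n\in C_0^\infty(\cC)$ such that
$Q(u)>0$ for every non-zero $u\in\cH(\cC)$ with
$\int u\zeta_0=\dots=\int u\zeta_n=0$.
\end{enumerate}
\end{lem}

\pf \emph{Assertion 1.} Expand the Jacobi field in spherical harmonics.
Each coefficient $f$ of degree $l$ tends to zero at both ends, and
satisfies
\[
r^{1-n}(r^{n-1}f')'+\big(|A|^2-l(l+n-2)r^{-2}\big)f=0,
\]
where $r=|x|$ and the derivatives are taken with respect to arc-length on
the generating curve. For $l=0$, the solutions are spanned by the Jacobi
fields associated with vertical translations and with dilations. The
first one is odd with limits $\pm1$, and the second one is even with limit
$h\ne0$, see \cite[Section 4.3]{BS}. Hence $f=0$.

For $l\ge1$, the solutions behave like $r^l$ or $r^{2-n-l}$ at each end.
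For $l=1$, the function $w=r^{1-n}$ is a solution, which corresponds to the
fields $\nu_a$, and $f$ must be a multiple of $w$. For $l\ge2$, the
quotient $f/w$ tends to zero at both ends and satisfies
$\big(r^{n-1}w^2(f/w)'\big)'=c\,r^{n-3}w^2(f/w)$ with $c>0$. It vanishes by
the maximum principle.

\emph{Assertion 2.} The catenoid has index one \cite{TZ}. Choose
$\varphi\in C_0^\infty(\cC)$ with $Q(\varphi)<0$, and a rotation invariant
function $\chi_0\in C_0^\infty(\cC)$, with $\chi_0\ge0$ and
$\chi_0\not\equiv0$. Let $\zeta_0=J\varphi$ and $\zeta_j=\chi_0\nu_j$ for
$1\le j\le n$. As in the proof of Property \ref{P-ind}, the condition
$\int u\zeta_0=0$ implies that $Q(u)\ge0$, with equality only if $u$ is a
Jacobi field. A Jacobi field in $L^{2n/(n-2)}$ tends to zero at infinity,
by interior estimates. It is therefore some $\nu_a$, and the other
conditions give $a=0$. \qed

\subsection{Construction}

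Define $b_0>0$ by $b_0^{\,n-1}=2^{2-n}$. Let $b\in[b_0/2,2b_0]$, and let $d$
be large. The constants $C$ below depend neither on $b$ nor on $d$. Set
$p_0=0$ and $p_\pm=\pm de_1$, and consider the three catenoids
\[
\cC_0=b\,\cC+bh\,e_z,\qquad\cC_\pm=\cC+p_\pm-h\,e_z .
\]
The first one is asymptotic to $\{z=2bh\}$ and $\{z=0\}$, and the other two
to $\{z=0\}$ and $\{z=-2h\}$. Fix a smooth function $\chi:\R_+\to[0,1]$,
equal to $1$ on $[0,\frac18]$ and to $0$ on $[\frac14,\infty[$. On each end
of $\cC_i$, multiply the vertical distance to the asymptotic hyperplane by
$\chi(|x-p_i|/d)$. Starting from the union of the three hyperplanes,
replace, inside each cylinder $\{|x-p_i|\le d/4\}$, the two hyperplanes
asymptotic to $\cC_i$ by this modified catenoid.

We obtain a connected, properly embedded hypersurface $S=S(d,b)$ with
three flat ends, and with a tubular neighborhood of uniform width. It is
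invariant under the group $\Gamma=\mathrm{O}(1)\times\mathrm{O}(n-1)$
acting on $(x_1;x_2,\dots,x_n)$. In this subsection, the functions on $S$
are assumed to be $\Gamma$-invariant.

Introduce the weight $\omega=1+\min_i|x-p_i|$. For a small fixed
$\epsilon_0>0$, let $B_q$ be the geodesic ball of $S$ with center $q$ and
radius $\epsilon_0\omega(q)$, dilated by the factor $1/\omega(q)$. These
balls are graphs with uniformly bounded derivatives. We use the weighted
H\"older norms
\[
\|u\|_{j,\beta}=\sup_{q\in S}\ \omega(q)^\beta\,\|u\|_{C^{j,1/2}(B_q)} .
\]
The mean curvature $H_S$ is supported in the annuli
$d/8\le|x-p_i|\le d/4$, where it is $O(d^{-n})$ together with its scaled
derivatives. Hence,
\begin{equation}\label{E-err}
\|H_S\|_{0,5/2}\le Cd^{5/2-n}.
\end{equation}
We normalize the mean curvature so that the Laplacian of the position
vector is $H\nu$. The normal graph of $u$ over $S$ then has mean curvature
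$H(u)=H_S-Ju+\mathcal R(u)$, where $J=-\Delta-|A|^2$ on $S$. Working in the
balls $B_q$, we see that $\mathcal R(0)=0$ and that, for small $u$ and $v$,
\begin{equation}\label{E-quad}
\|\mathcal R(u)-\mathcal R(v)\|_{0,5/2}\le
C\big(\|u\|_{2,1/2}+\|v\|_{2,1/2}\big)\,\|u-v\|_{2,1/2}.
\end{equation}
Finally, let $Z$ be the $\Gamma$-invariant function which is equal to
$\pm\chi_0\nu_1$ on the neck of $\cC_\pm$, and to zero elsewhere.

\begin{lem}\label{L-lin}
For $d$ large enough, and for any $f$ with $\|f\|_{0,5/2}<\infty$, there is
a unique pair $(u,\lambda)$, with $\|u\|_{2,1/2}<\infty$ and
$\lambda\in\R$, such that
\[
Ju+\lambda Z=f,\qquad\int_SuZ=0 .
\]
It satisfies $\|u\|_{2,1/2}+|\lambda|\le C\|f\|_{0,5/2}$.
\end{lem}

\pf We first prove the estimate. If it fails, the Schauder estimates
provide a sequence of solutions with $d\to\infty$, with $b$ convergent, and
with
\[
\sup\omega^{1/2}|u|+|\lambda|=1,\qquad\|u\|_{2,1/2}\le C,\qquad
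\|f\|_{0,5/2}\to0 .
\]
We pass to subsequences freely. On the neck $\cC_+$, the limit satisfies
$Ju+\lambda Z=0$, with $u=O(r^{-1/2})$ and $\nabla u=O(r^{-3/2})$.
Multiplying by $\nu_1=O(r^{1-n})$ and integrating by parts, we find that
$\lambda=0$. By Lemma \ref{L-cat} and by $\mathrm{O}(n-1)$-invariance, $u$ is
a multiple of $\nu_1$, and the condition $\int uZ=0$ gives $u=0$. The same
holds on $\cC_-$. On $\cC_0$, the limit vanishes by Lemma \ref{L-cat} and by
$\Gamma$-invariance.

Since $\lambda\to0$, there are points $q$ with
$\omega(q)^{1/2}|u(q)|\ge\frac12$. If $\omega(q)$ remains bounded, then $q$
must lie on a flat sheet which passes above or below a neck. In the limit,
we obtain a non-zero harmonic function on $\R^n$ which tends to zero at
infinity, and this is impossible. If $\omega(q)\to\infty$, dilate the sheet
through $q$ by $1/\omega(q)$ about $q$, and multiply $u$ by
$\omega(q)^{1/2}$. We obtain a non-zero harmonic function on
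$\R^n\setminus X$, where $X$ is finite and non-empty, and this function is
bounded by $\mathrm{dist}(\cdot,X)^{-1/2}$. Since $\frac12<n-2$, the
singularities are removable, and we reach the same contradiction.

For fixed $d$, the ends of $S$ are Euclidean and $0<\frac12<n-2$, so that
$\Delta$ is an isomorphism between the two weighted spaces (see for
instance \cite[Section 9]{LP}). Since $A$ has compact support, the map
$(u,\lambda)\mapsto(Ju+\lambda Z,\int uZ)$ is Fredholm of index zero. It is
injective by the estimate, hence bijective. \qed

By Lemma \ref{L-lin}, (\ref{E-err}), (\ref{E-quad}) and the contraction
principle, for $d$ large there is a unique small solution $(u,\lambda)$ of
$H(u)=\lambda Z$ with $\int uZ=0$. It satisfies
\begin{equation}\label{E-sol}
\|u\|_{2,1/2}+|\lambda|\le Cd^{5/2-n}.
\end{equation}
For fixed $d$, it depends continuously on $b$, as one sees by identifying
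the hypersurfaces $S(d,b)$ through a smooth family of equivariant
diffeomorphisms which are vertical translations near infinity. Let
$\Sigma(d,b)$ be the normal graph of $u$. It is properly embedded.

\begin{lem}\label{L-bal}
For $d$ large enough, there exists $b\in[b_0/2,2b_0]$ such that
$\Sigma(d,b)$ is minimal.
\end{lem}

\pf Fix $b$ and let $d\to\infty$. Away from the necks, write the middle and
bottom sheets of $\Sigma(d,b)$ as
\[
z=d^{2-n}v_2(x/d),\qquad z=-2h+d^{2-n}v_3(x/d).
\]
Let $X=\{0,\pm e_1\}$. By (\ref{E-sol}), the functions $v_2$ and $v_3$ are
bounded in $C^{2,1/2}$ on compact subsets of $\R^n\setminus X$, where they
differ from the corresponding functions for $S$ by at most
$C\,\mathrm{dist}(\cdot,X)^{-1/2}$. Their limits are thus harmonic, tend to
zero at infinity, and have the singular parts prescribed by the catenoids.
It follows that
\[
v_2\to b^{n-1}\Phi(x)-\Phi(x-e_1)-\Phi(x+e_1),\qquad
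v_3\to\Phi(x-e_1)+\Phi(x+e_1)
\]
in $C^2_{\mathrm{loc}}(\R^n\setminus X)$.

Let $\Omega$ be the component of $\Sigma(d,b)\cap\{|x-p_+|\le d/2\}$ which
contains the neck. On the one hand,
$\int_\Omega\Delta x_1=\lambda\int_\Omega Z\nu_1$, and the last integral
tends to $\int_\cC\chi_0\nu_1^2>0$. On the other hand,
$\int_\Omega\Delta x_1$ is the flux of $\nabla x_1$ through the two
components of $\partial\Omega$. On the graph of a function $f$, the flux
over a sphere with outer normal $\mathbf n$ is
\[
\int\Big(\sqrt{1+|Df|^2}\ \mathbf n_1
-\frac{\partial_1f\,\partial_{\mathbf n}f}{\sqrt{1+|Df|^2}}\Big).
\]
Since $\int\mathbf n_1=0$, we obtain
\[
d^{n-1}\int_\Omega\Delta x_1=\mathcal F(v_2)+\mathcal F(v_3)+o(1),\qquad
\mathcal F(v)=\int_{|x-e_1|=\frac12}
\tfrac12|Dv|^2\mathbf n_1-\partial_1v\,\partial_{\mathbf n}v .
\]
Assume that $v=c\,\Phi(x-e_1)+\tilde v$, with $\tilde v$ harmonic in the
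ball $|x-e_1|\le\frac12$. The field $\frac12|Dv|^2e_1-\partial_1v\,Dv$ is
divergence free away from $e_1$, and shrinking the sphere gives
$\mathcal F(v)=|S^{n-1}|\,c\,\partial_1\tilde v(e_1)$. Hence,
\[
d^{n-1}\int_\Omega\Delta x_1\ \to\
|S^{n-1}|\big((b^{n-1}-2^{1-n})-2^{1-n}\big)
=|S^{n-1}|\,(b^{n-1}-b_0^{\,n-1}).
\]
For $d$ large, $\lambda$ is therefore negative when $b=b_0/2$, and positive
when $b=2b_0$. It vanishes at some intermediate value. \qed

\subsection{The index of the examples}

Let $\Sigma_d$ be a minimal hypersurface given by Lemma \ref{L-bal}. We
estimate its index by the upper semi-continuity of the sum of the index
and the nullity, a principle for which we refer to \cite{Wo}, and which we
prove directly in our situation.

\begin{thm}\label{T-ex}
Let $n\ge3$. For $d$ large enough, the following properties hold.
\begin{enumerate}
\item The minimal hypersurface $\Sigma_d\subset\R^{n+1}$ is complete,
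connected and embedded. It has three ends and finite total curvature.
\item Any subspace of $\cH(\Sigma_d)$ on which $Q\le0$ has dimension at most
$3(n+1)$.
\item The index of $\Sigma_d$ is at most $n+4$.
\end{enumerate}
\end{thm}

\pf \emph{Assertion 1.} It only remains to check the total curvature. By
(\ref{E-sol}),
\begin{equation}\label{E-curv}
|A_{\Sigma_d}|\le|A_S|+Cd^{5/2-n}\omega^{-5/2}.
\end{equation}
We have $|A_S|\le C\omega^{-n}$ on the three modified catenoids and $A_S=0$
elsewhere, and $\int_S\omega^{-5n/2}\le C$. The assertion follows. We also
see that the integral of $|A_{\Sigma_d}|^n$, outside the parts of the three
necks where $|x-p_i|\le R$, is arbitrarily small when $R$ and $d$ are
large.

\medskip

\emph{Assertion 2.} Assume that the assertion fails along a sequence
$d\to\infty$, for which we may assume that $b$ converges. Transplant the
functions $\zeta_0,\dots,\zeta_n$ of Lemma \ref{L-cat} to each of the three
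necks. We can find $\psi\in\cH(\Sigma_d)$, orthogonal to these $3(n+1)$
functions, such that
\[
1=\int_{\Sigma_d}|\nabla\psi|^2\le\int_{\Sigma_d}|A|^2\psi^2 .
\]
The Sobolev inequality $\|\psi\|_{2n/(n-2)}\le C(n)\|\nabla\psi\|_2$ holds
on any minimal hypersurface \cite{MS}. On the three necks, a subsequence
therefore converges, weakly in $W^{1,2}_{\mathrm{loc}}$ and strongly in
$L^2_{\mathrm{loc}}$, to functions $\psi_i\in\cH(\cC_i)$ which satisfy the
orthogonality conditions of Lemma \ref{L-cat}. H\"older's inequality and
the observation which follows (\ref{E-curv}) give
\[
\sum_i\int_{\cC_i}|A|^2\psi_i^2=\lim\int_{\Sigma_d}|A|^2\psi^2\ \ge\ 1\ \ge\
\sum_i\int_{\cC_i}|\nabla\psi_i|^2 .
\]
The $\psi_i$ are thus not all zero, and $\sum_iQ(\psi_i)\le0$. This
contradicts Lemma \ref{L-cat}.

\medskip

\emph{Assertion 3.} Consider the Killing fields
\[
K=a+x_1c-\bra c,x\ket\,e_1,\qquad a,c\in\R^n,\quad\bra c,e_1\ket=0 .
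\]
They form a space of dimension $2n-1$. By Property \ref{P-hor}, their normal
components are Jacobi fields in $\cH(\Sigma_d)$. For $d$ large, no non-zero
$K$ is tangent to $\Sigma_d$. Indeed, assume the contrary along a sequence
$d\to\infty$, normalize $K$ by $|a|+d|c|=1$, and let $a\to a_\infty$ and
$dc\to c_\infty$. On the three necks, $K$ converges to the constant
horizontal fields $a_\infty$ and $a_\infty\pm c_\infty$. Each of them is
tangent to a catenoid, hence zero, which contradicts the normalization.

Adding these Jacobi fields to a negative definite subspace of dimension
$\Ind(\Sigma_d)$, we obtain a space of dimension $\Ind(\Sigma_d)+2n-1$ on
which $Q\le0$. By Assertion 2, we have
$\Ind(\Sigma_d)\le3(n+1)-(2n-1)=n+4$. \qed

\textbf{Remark.} Theorems \ref{T-gap} and \ref{T-ex} leave six possible
values for $i(n)$. We do not know which one is correct.

\section{Appendix A}

We recall a standard fact about the Grassmannian $\Gr_3(\R^{\ell+1})$ of
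$3$-dimensional linear subspaces of $\R^{\ell+1}$.

\begin{lem}\label{L-top}
Let $\ell\ge3$, and let
$\sigma_1,\dots,\sigma_{\ell-2}:\Gr_3(\R^{\ell+1})\to\R^{\ell+1}$ be
continuous maps such that $\sigma_j(P)\in P$ for all $P$. Then these maps
have a common zero.
\end{lem}

\pf The maps form a section of the sum of $\ell-2$ copies of the
tautological bundle. The rank $3(\ell-2)$ of this sum is equal to the
dimension of the closed manifold $\Gr_3(\R^{\ell+1})$. The number of zeros
of a smooth section, transverse to the zero section, is therefore
independent of the section modulo two. A continuous section without zeros
could be approximated by a smooth one, so that it suffices to exhibit a
transverse section with exactly one zero.

Fix orthonormal vectors $v_1,\dots,v_{\ell-2}$, and let $s_j(P)$ be the
orthogonal projection of $v_j$ onto $P$. The only common zero of the $s_j$
is $P_0=\{v_1,\dots,v_{\ell-2}\}^\perp$. Near $P_0$, write $P$ as the graph
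of a linear map $B:P_0\to P_0^\perp$. Then $s_j(P)=B^*v_j+O(|B|^2)$, and the
map $B\mapsto(B^*v_1,\dots,B^*v_{\ell-2})$ is an isomorphism. The zero is
thus transverse. \qed

\begin{thebibliography}{99}

\bibitem{An} M.~T. Anderson, \emph{The compactification of a minimal
submanifold in Euclidean space by the Gauss map}, IH\'ES preprint, 1984.

\bibitem{BS} P. B\'erard and R. Sa Earp, \emph{Lindel\"of's theorem for
catenoids revisited}, arXiv:0907.4294.

\bibitem{CG} O. Chodosh and M. Gianocca, \emph{Minimal hypersurfaces of
Morse index one}, arXiv:2607.27444.

\bibitem{CL} O. Chodosh and C. Li, \emph{Stable minimal hypersurfaces in
$\R^4$}, Acta Math. 233 (2024).

\bibitem{CLMS} O. Chodosh, C. Li, P. Minter and D. Stryker, \emph{Stable
minimal hypersurfaces in $\R^5$}, arXiv:2401.01492.

\bibitem{CM1} O. Chodosh and D. Maximo, \emph{On the topology and index of
minimal surfaces}, J. Differential Geom. 104 (2016).

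\bibitem{CM2} O. Chodosh and D. Maximo, \emph{On the topology and index of
minimal surfaces II}, J. Differential Geom. 123 (2023).

\bibitem{Co} A. Coutant, \emph{D\'eformation et construction de surfaces
minimales}, Thesis, Universit\'e Paris-Est, 2012.

\bibitem{FP} S. Fakhi and F. Pacard, \emph{Existence result for minimal
hypersurfaces with a prescribed finite number of planar ends}, Manuscripta
Math. 103 (2000).

\bibitem{He} J. Hersch, \emph{Quatre propri\'et\'es isop\'erim\'etriques de
membranes sph\'eriques homog\`enes}, C. R. Acad. Sci. Paris 270 (1970).

\bibitem{LS} H.~B. Lawson and J. Simons, \emph{On stable currents and their
application to global problems in real and complex geometry}, Ann. of
Math. 98 (1973).

\bibitem{LP} J.~M. Lee and T.~H. Parker, \emph{The Yamabe problem}, Bull.
Amer. Math. Soc. 17 (1987).

\bibitem{CLi} C. Li, \emph{Index and topology of minimal hypersurfaces in
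$\R^n$}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{JLi} J. Li, \emph{Catenoid-sharp index-topology estimates for
minimal hypersurfaces}, arXiv:2609.03424.

\bibitem{LR} F.~J. L\'opez and A. Ros, \emph{Complete minimal surfaces with
index one and stable constant mean curvature surfaces}, Comment. Math.
Helv. 64 (1989).

\bibitem{Ma} L. Mazet, \emph{Stable minimal hypersurfaces in $\R^6$},
arXiv:2405.14676.

\bibitem{MS} J.~H. Michael and L.~M. Simon, \emph{Sobolev and mean-value
inequalities on generalized submanifolds of $\R^n$}, Comm. Pure Appl.
Math. 26 (1973).

\bibitem{PW} F. Pacella and T. Weth, \emph{Symmetry of solutions to
semilinear elliptic equations via Morse index}, Proc. Amer. Math. Soc. 135
(2007).

\bibitem{Sc} R. Schoen, \emph{Uniqueness, symmetry, and embeddedness of
minimal surfaces}, J. Differential Geom. 18 (1983).

\bibitem{SZ} Y.-B. Shen and X.-H. Zhu, \emph{On stable complete minimal
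hypersurfaces in $\R^{n+1}$}, Amer. J. Math. 120 (1998).

\bibitem{TZ} L.-F. Tam and D. Zhou, \emph{Stability properties for the
higher dimensional catenoid in $\R^{n+1}$}, Proc. Amer. Math. Soc. 137
(2009).

\bibitem{TU} F. Torralbo and F. Urbano, \emph{On stable compact minimal
submanifolds}, Proc. Amer. Math. Soc. 142 (2014).

\bibitem{Tr} M. Traizet, \emph{An embedded minimal surface with no
symmetries}, J. Differential Geom. 60 (2002).

\bibitem{Ty} J. Tysk, \emph{Finiteness of index and total scalar curvature
for minimal hypersurfaces}, Proc. Amer. Math. Soc. 105 (1989).

\bibitem{Wo} M. Workman, \emph{Upper semicontinuity of index plus nullity
for minimal and CMC hypersurfaces}, preprint, 2023.

\end{thebibliography}

\end{document}
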